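# Reciprocity and functoriality for split reductive groups over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a global function field of characteristic $p$, and let $G$ be a split reductive group whose Weyl group has order prime to $p$. We prove that every irreducible $\ell$-adic Galois representation of $F$ with values in $\check G$, ramified in any way at finitely many places, comes from a globally generic cuspidal automorphic representation. Weak Langlands functoriality from any reductive group to $G$ follows. We also construct Hecke eigensheaves for wildly ramified local systems. The proof specializes the unramified geometric Langlands theorem in characteristic zero to a singular curve over a finite field.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve over $\mathbb F_q$, of characteristic $p$, with function field $F$ and adèles $\mathbb A$. Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $G$ be a split connected reductive group with Weyl group $W$.

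A *parameter* is a continuous homomorphism $\sigma:\mathrm{Gal}_F\to\check G(\overline{\mathbb Q}_\ell)$ that is unramified at almost all places. It is *irreducible* if its image lies in no proper parabolic subgroup. We write $c(\pi_v)$ for the Satake parameter of an unramified representation.

Lysenko [Ly] realizes unramified functoriality between $GSp_{2n}$ and $GSO_{2m}$ by theta-lifting, and uses it to attach Hecke eigensheaves to certain $GSp_4$-local systems. Two general questions lie behind that paper. Is every parameter automorphic? Is every morphism of dual groups realized by a transfer? We answer both when $p\nmid |W|$.

**Theorem A (reciprocity).** Assume $p\nmid|W|$. For every parameter $\sigma$ there is an automorphic representation $\pi$ of $G(\mathbb A)$ such that $c(\pi_v)$ is conjugate to $\sigma(\mathrm{Frob}_v)^{ss}$ for almost all $v$. If $\sigma$ is irreducible, $\pi$ can be chosen cuspidal and globally generic.

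**Corollary B (functoriality and base change).** Assume $p\nmid|W|$. Let $H$ be any connected reductive group over $F$, and let $\xi:{}^LH\to\check G$ be an algebraic homomorphism, where ${}^LH$ is formed with a finite Galois group. Let $\pi$ be a cuspidal representation of $H(\mathbb A)$ with central character of finite order.

Then there is an automorphic representation $\pi'$ of $G(\mathbb A)$ with $c(\pi'_v)=\xi(c(\pi_v))$ for almost all $v$. More generally, for every finite separable extension $F_1/F$ there is one of $G(\mathbb A_{F_1})$ with $c(\pi'_{v_1})=\xi(c(\pi_v))^{\deg(v_1/v)}$ for almost all $v_1\mid v$.

**Theorem C (ramified eigensheaves).** Assume that $p\nmid|W|$, that the centre of $G$ is a torus, and that $\sigma$ is irreducible. For some effective divisor $D$, the stack of $G$-bundles on $X$ with level $D$ carries a constructible Weil Hecke eigensheaf with eigenvalue $\sigma|_{X\smallsetminus D}$ and nonzero trace function over $\mathbb F_q$.

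The hypothesis on $p$ reads $p>2$ for $GSp_4$, $p>3$ for $G_2$ and $F_4$, and $p>7$ for $E_8$. We do not bound the level or compute multiplicities.

### Previous results

- For $GL_n$ the correspondence is due to Drinfeld and L. Lafforgue [LL]. V. Lafforgue [VL] constructed the automorphic-to-Galois direction for all reductive groups.
- In the converse direction, Böckle, Harris, Khare and Thorne [BHKT] proved that everywhere unramified parameters with Zariski dense image become automorphic over a finite extension of $F$. Cyclic base change of almost all prime degrees is proved, under a technical hypothesis, in [BFHKT].
- The unramified geometric Langlands conjecture is proved in characteristic zero [GLC]. Gaitsgory and Raskin [GR] deduced it in characteristic $p$ over a union of components of the stack of local systems. The preprint [O1] shows that no component is missing, under restrictions on $p$. These results concern everywhere unramified parameters.
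- With ramification, eigensheaves were known for special families, such as rigid local systems [HNY]. The preprints [O2] treat certain tame unipotent parameters with Zariski dense image. They obtain Frobenius structures for $SL_n$ after a finite extension of the constants.

Our results allow arbitrary wild ramification and arbitrary image, and need no extension of $F$. They rely on [GLC] and on the characteristic-zero theorem of [GR]. They do not use the results of [O1] or [O2].

### Method

There are two new ingredients.

1. Every parameter, however ramified, is the reduction of an *unramified* local system on a smooth projective curve in characteristic zero, compatibly with Frobenius (Theorem 5.1). The special fibre is a singular Gorenstein curve having a component birational to $X$.
2. In any such degeneration, specializing a Hecke eigensheaf preserves the dimension of its first Whittaker coefficient (Theorem 4.1).

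Frobenius has nonzero trace on a one-dimensional space. So the specialized eigensheaf gives a nonzero automorphic form.

Specialization from characteristic zero is the strategy of [GR], and nodal degenerations appear in [NY]. Section 3 adapts to singular curves the argument of [O1] with two Hecke modifications and a quadric, which builds on [AGKRRV, §20]. We prove the version we need in full. Section 4 is inspired by the microlocal description of Whittaker coefficients in [FR] and [NT].

## 2. Conventions and quoted results

Let $O$ be the unramified extension of $\mathbb Z_p$ with residue field $\mathbb F_q$. Put $K=\overline{\mathbb Q}_p$, with valuation ring $R$ and residue field $k=\overline{\mathbb F}_q$. Fix compatible $\ell$-power roots of $p$ and put $O_\infty=O[p^{1/\ell^\infty}]$. Its residue field is $\mathbb F_q$.

In §§2–4 we assume that $p\nmid|W|$ and that the centre of $G$ is a torus.

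### 2.1 Lie theory

Fix a pinning $(T,B,e_{\alpha_1},\dots,e_{\alpha_r})$ over $O$, and let $N$ be the unipotent radical of $B$. Since the centre is a torus, there is a cocharacter $\rho$ with $\langle\alpha_i,\rho\rangle=1$ for all $i$. It defines a grading $\mathfrak g=\bigoplus\mathfrak g_n$.

The prime $p$ is very good, so the following standard facts hold [Rc, §§3–4], [BČ, §4]. There is a perfect invariant symmetric form $(\,,)$ on $\mathfrak g$. Define $f\in\mathfrak g_{-1}$ by $(f,e_{\alpha_i})=1$. Then $\mathfrak g=[f,\mathfrak g]\oplus\mathfrak s$ for a graded submodule $\mathfrak s\subset\mathfrak b$. The adjoint quotient $\chi:\mathfrak g\to\mathfrak g/\!/G$ restricts to an isomorphism on $f+\mathfrak s$.

### 2.2 Sheaves over $R$

Complexes are constructible $\overline{\mathbb Q}_\ell$-complexes, and functors are derived. On a stack, constructibility is required on each quasi-compact open. For $Z$ locally of finite presentation over $R$, let $j:Z_K\to Z$ be the inclusion and put
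$$\Phi(\mathcal K)=\mathrm{Cone}(\mathcal K\to j_*j^*\mathcal K).$$
This complex is supported on $Z_k$. The functor $\Phi$ commutes with smooth pullback, proper pushforward, and tensor product with a lisse sheaf.

By [HS, Theorem 1.7], $j^*$ is an equivalence from complexes that are universally locally acyclic (ULA) over $R$ to complexes on $Z_K$, with inverse $j_*$. Thus $\mathcal K$ is ULA if and only if $\Phi(\mathcal K)=0$.

Let $\mathbb G_m$ act on an affine $R$-scheme $M$ of finite presentation. Let $M^0\xleftarrow{q^\pm}M^\pm\xrightarrow{i^\pm}M$ denote the fixed locus, attractor and repeller. For equivariant $\mathcal K$, Braden's theorem over a base gives
$$\mathrm{hyp}^\pm\mathcal K:=q^\pm_!\,i^{\pm*}\mathcal K\;\cong\;q^\mp_*\,i^{\mp!}\mathcal K.\tag{1}$$
This is [Ri, Theorem B], with the usual passage from torsion to $\ell$-adic coefficients. The first expression commutes with $j^*$ and the second with $j_*$. Hence $\mathrm{hyp}^\pm$ commutes with $\Phi$.

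### 2.3 Curves and eigensheaves

An *admissible curve* is a pair $(\mathcal Y,\mathcal Y^\circ)$ such that:

- $\mathcal Y$ is a flat projective curve over $O$ with smooth geometrically connected generic fibre and reduced special fibre $Y_0$;
- the relative dualizing sheaf $\omega$ is an ample line bundle;
- $\mathcal Y^\circ\subset\mathcal Y$ is an $O$-smooth open whose complement is a finite subset of $Y_0$.

Let $\mathcal B$ be the stack of $G$-bundles on $\mathcal Y_R$. It is smooth over $R$. By Serre duality, its cotangent vectors at $P$ are Higgs fields $\phi\in H^0(\mathrm{ad}P\otimes\omega)$. Regluing $P$ at a smooth point $x$ by $1+\epsilon\eta$ gives a tangent vector, which pairs with $\phi$ to $\mathrm{Res}_x(\phi,\eta)$. We call $\phi$ *nilpotent* if $\chi(\phi)=0$.

For a finite set $I$ and $V\in\mathrm{Rep}(\check G^I)$, let $\mathrm H_V$ be the Hecke functor with legs in $(\mathcal Y^\circ)^I$. An *eigensheaf* with eigenvalue $\tau$ is a complex $\mathcal F$ with isomorphisms $\mathrm H_V\mathcal F\cong\mathcal F\boxtimes V_\tau$, compatible with composition, permutation and fusion of legs.

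**Lemma 2.1.** Let $\tau$ be a $\check G$-local system on $\mathcal Y^\circ_R$, and let $\mathcal F_K$ be an eigensheaf on $\mathcal B_K$ with eigenvalue $\tau_K$. Then $\mathcal F=j_*\mathcal F_K$ and its special fibre $\mathcal F_k$ are eigensheaves with eigenvalues $\tau$ and $\tau_k$.

*Proof.* The Satake kernels are ULA, with proper support, over $\mathcal B\times(\mathcal Y^\circ)^I$ through either projection. This is local at the legs, so it is the usual statement for smooth curves (see [GR]). Hence $\mathrm H_V$ preserves ULA complexes and commutes with restriction to fibres. Since $j^*$ is fully faithful on ULA complexes, the isomorphisms and their compatibilities extend from the generic fibre. ∎

### 2.4 The Whittaker coefficient

Let $P_\rho$ be the $T$-bundle $\rho(\omega)$. The induced $G$-bundle has adjoint bundle $\bigoplus\mathfrak g_n\otimes\omega^n$. Let $\mathcal B_N$ classify $B$-bundles whose $T$-bundle is identified with $P_\rho$. The simple roots give a map
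$$w:\mathcal B_N\to H^1(\omega)^r=\mathbf A^r.$$
The fibres of $\mathcal Y$ are reduced and $\omega$ is ample, so $H^1(\omega^n)=0$ for $n\ge2$. Thus $w$ is a gerbe whose stabilizers are iterated extensions of vector groups. For any complex $\mathcal F$ on $\mathcal B$, its $*$-pullback to $\mathcal B_N$ is therefore $w^*\mathcal E$ for a unique $\mathcal E$. Through $\rho$, the complex $\mathcal E$ is equivariant for scaling.

Work on a geometric fibre. Let $\mathrm{sum}:\mathbf A^r\to\mathbf A^1$ be the sum of coordinates, $\iota:\mathbb G_m\to\mathbf A^1$ the inclusion, and $\mathcal K=\mathrm{sum}_!\mathcal E$. By equivariance, $R\Gamma(\mathbf A^1,\mathcal K)$ is the stalk $\mathcal K_0$. The cone of the resulting map from the constant complex $\mathcal K_0$ to $\mathcal K$ is $\iota_!$ of a constant complex. We call that constant complex $\mathrm{Wh}(\mathcal F)$.

For any $\mathcal J$ on $\mathbf A^1$ with $R\Gamma_c(\mathbf A^1,\mathcal J)=0$, we obtain
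$$R\Gamma_c(\mathbf A^r,\mathcal E\otimes\mathrm{sum}^*\mathcal J)\cong\mathrm{Wh}(\mathcal F)\otimes R\Gamma_c(\mathbb G_m,\mathcal J).\tag{2}$$
This applies to $\iota_*\overline{\mathbb Q}_\ell$, for which the last factor has dimension $2$. Over $k$ it also applies to an Artin–Schreier sheaf $\mathcal L_\psi$, for which the last factor has dimension $1$. Here and below, the dimension of a complex is the total dimension of its cohomology.

### 2.5 The input from characteristic zero

**Theorem 2.2** ([GLC], [GR], [FR])**.** Let $\tau$ be an irreducible $\check G$-local system on $\mathcal Y_K$. The category of ind-constructible eigensheaves with eigenvalue $\tau$ is equivalent to the category of complexes of vector spaces. Its generator $\mathcal F_\tau$ can be taken to be a constructible perverse sheaf, and $\dim\mathrm{Wh}(\mathcal F_\tau)=1$.

The equivalence is the fibre at $\tau$ of the Langlands equivalence [GR, Theorem 1.3.9(ii)]. It is given by the first Whittaker coefficient [GR, §1.2]. For perversity see [FR] and the section on eigensheaves in [GLC, I]. The comparison of $\ell$-adic and Betti sheaves over $K\cong\mathbb C$ is in [GR, §2].

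The coefficient in these sources differs from ours in two ways. First, it uses $!$-restriction. Verdier duality exchanges the two versions, and takes the generator for $\tau$ to the generator for its Chevalley twist. Second, it uses a $T$-bundle differing from $P_\rho$ by a torsor under the centre. Translation by such a torsor commutes with Hecke functors, so it preserves the generator.

We also use that every eigensheaf on $\mathcal B_K$ has nilpotent singular support [AGKRRV, Theorem 14.4.3].

## 3. Restriction to hypersurfaces

In §§3–4, $\tau$ and $\mathcal F$ are as in Lemma 2.1.

**Lemma 3.1.** Let $\phi\in\mathfrak g_k[[z]]$ with $\phi(0)$ not nilpotent. After conjugating $\phi$ by $G(k[[z]])$, there is a cocharacter $\lambda$ of $T$, with weight spaces $\mathfrak g(n)$, such that:

(a) $\phi\in\mathfrak g(0)[[z]]$;

(b) $\mathrm{ad}\,\phi(0)$ is invertible on $\mathfrak g(n)$ for $n\ne0$;

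(c) $(\phi(0),d\lambda)\ne0$.

*Proof.* Conjugate so that the Jordan decomposition $\phi(0)=s+\nu$ has $0\ne s\in\mathfrak t$ and $\nu\in\mathfrak n$. Choose a cocharacter $\mu$ with $(s,d\mu)\neq0$. Let $W_s$ be generated by the reflections in the roots $\alpha$ with $d\alpha(s)=0$, and put $\lambda=\sum_{y\in W_s}y\mu$. Since $W_s$ fixes $s$,
$$(\phi(0),d\lambda)=|W_s|\,(s,d\mu)\ne0.$$
These roots vanish on $\lambda$, so the centralizer of $s$ lies in $\mathfrak g(0)$. This gives $\phi(0)\in\mathfrak g(0)$ and (b). By (b), successive conjugations remove the components of $\phi$ outside $\mathfrak g(0)$, order by order in $z$. ∎

Let $M$ be a scheme with a smooth map $M\to\mathcal B$, $b\mapsto P_b$, and let $t$ be a function on $M$. Let $C(t)\subset M$ be the closed subscheme where the relative differential $dt$ is the pullback of a nilpotent Higgs field.

**Proposition 3.2.** Let $Z=\{t=0\}$. Then $\Phi(\mathcal F|_Z)$ is supported on $C(t)$.

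*Proof.* Let $m\in Z(k)$ lie outside $C(t)$. If $dt_m$ is not the pullback of any Higgs field, then $Z\to\mathcal B$ is smooth at $m$, and we are done.

Otherwise $dt_m$ is the pullback of a non-nilpotent $\phi$. Choose $x\in\mathcal Y^\circ(k)$ where $\phi$ is not nilpotent. Choose a coordinate $z$ at $x$, a trivialization of $P_m$ on the disc, and $\lambda$ as in Lemma 3.1. Put $d=\dim\mathrm{Gr}^\lambda$.

Let $M'$ classify triples $(b,y,P')$, where $b\in M$, $y\in\mathcal Y^\circ$, and $P'$ is a modification of $P_b$ at $y$ of type exactly $\lambda$. Let $M''$ classify in addition a modification $P''$ of $P'$ at $y$ of the inverse type. Let $\overline M''\supset M''$ be defined using the Schubert closure for the second modification.

The map $\overline M''\to M'$ is proper. The map $M''\to M'$ is smooth of dimension $d$, and it has a section $\Delta$ given by $P''=P_b$. Let $Z',Z'',\overline Z''$ be the loci $t(b)=0$. Let $m'\in Z'$ be the modification of $P_m$ at $x$ by $z^\lambda$, and put $m''=\Delta(m')$.

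*Step 1. The map $P':Z'\to\mathcal B$ is smooth at $m'$.*

The map $P':M'\to\mathcal B$ is smooth. So we must show that $dt$ at $m'$ is not the pullback of a Higgs field $\phi'$ on $P'$. Suppose it is. Regluing $P_m$ and $P'$ simultaneously at points other than $x$ shows that $\phi'=\phi$ away from $x$.

Now keep $b=m$ fixed and move the modification to
$$(z-\epsilon)^\lambda=z^\lambda(1-\epsilon\,d\lambda/z).$$
This tangent vector is killed by $dt$. It pairs with $\phi'$ to $\pm(\phi(0),d\lambda)\ne0$, a contradiction.

*Step 2. A normal form at $m''$.*

Since $M\to\mathcal B$ is smooth, étale locally at $m''$ the map $P''$ lifts to a map $\beta:M''\to M$ extending the tautological lift $b$ on $\Delta$. Let $u_1,\dots,u_d$ be local equations of $\Delta$. Then
$$t(b)=t(\beta)+\sum u_iv_i$$
for some functions $v_i$. We claim that $v(m'')=0$ and that
$$(\beta,y,u,v):M''\to M\times\mathcal Y^\circ\times\mathbf A^{2d}$$
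is étale at $m''$.

Both sides are smooth over $R$ of the same dimension. The common kernel of $du$, $d\beta$ and $dy$ is the tangent space to the fibre $\mathrm{Gr}^\lambda\subset\Delta$ over $(m,x)$. So it suffices to show that $v$ has a nondegenerate zero at $z^\lambda$ on this fibre.

For $P'$ in the fibre, let $\mathfrak l(P')\subset\mathfrak g((z))$ be its adjoint lattice. The normal space to $\Delta$ at $P'$ is $\mathfrak l(P')/(\mathfrak l(P')\cap\mathfrak g[[z]])$. Differentiating the equation above with $b$ fixed shows that $\sum v_i\,du_i$ is the functional
$$\eta\mapsto-\mathrm{Res}(\phi,\eta).$$
At $z^\lambda$ the lattice is $\bigoplus z^n\mathfrak g(n)[[z]]$, so this functional vanishes by (a). Its derivative along $\mathrm{Gr}^\lambda$ is the pairing $(\zeta,\eta)\mapsto-\mathrm{Res}([\phi,\zeta],\eta)$ between
$$\bigoplus_{n>0}\mathfrak g(n)[[z]]/z^n\qquad\text{and}\qquad\bigoplus_{n>0}z^{-n}\mathfrak g(-n)[[z]]\big/\mathfrak g(-n)[[z]].$$
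It is perfect by (b). This proves the claim.

Put $Q=\{t+\sum u_iv_i=0\}\subset M\times\mathbf A^{2d}$. Near $m''$, the scheme $Z''$ is étale over $Q\times\mathcal Y^\circ$, and $P''^*\mathcal F$ is pulled back from $M$.

*Step 3. The complex $\Phi(\mathcal F|_Q)$ vanishes at $(m,0,0)$.*

Let $\mathcal K=P''^*\mathcal F\otimes\mathrm{IC}$ on $\overline Z''$, where $\mathrm{IC}$ is the Satake kernel of the second modification. By the eigenproperty, its pushforward to $Z'$ is $P'^*\mathcal F$ tensored with a lisse sheaf. By Step 1 and proper base change, $\Phi(\mathcal K)$ has zero cohomology on the fibre over $m'$.

The map $Q\to M$ is smooth where $u\ne0$. So near $m''$, the support of $\Phi(\mathcal K)$ lies in $\Delta$, which meets this fibre only at $m''$. The stalk $\Phi(\mathcal K)_{m''}$ is therefore a direct summand of the cohomology of the fibre, and it vanishes. On $M''$ the kernel $\mathrm{IC}$ is a shifted constant sheaf, so Step 2 gives the assertion.

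*Step 4. Removing the quadratic term.*

If $d=0$, then $Q=Z$. Otherwise consider the projective quadric
$$\varpi:\overline Q=\Big\{t\,u_0^2+\sum u_iv_i=0\Big\}\subset M\times\mathbf P^{2d}\longrightarrow M.$$
The only non-smooth point above $m$ is $(m,0,0)$. By Step 3, $\Phi(\mathcal F|_M\otimes\varpi_*\overline{\mathbb Q}_\ell)_m=0$.

Off $Z$, the fibres are smooth quadrics of dimension $2d-1$. Over $Z$, the family is the constant cone over the split quadric of dimension $2d-2$. Powers of the hyperplane class thus give a triangle
$$\bigoplus_{i=0}^{2d-1}\overline{\mathbb Q}_\ell[-2i]\to\varpi_*\overline{\mathbb Q}_\ell\to\overline{\mathbb Q}_{\ell,Z}[-2d].$$
Tensor it with the ULA complex $\mathcal F|_M$. It follows that $\Phi(\mathcal F|_Z)_m=0$. ∎

## 4. Specialization preserves the Whittaker coefficient

**Theorem 4.1.** $\dim\mathrm{Wh}(\mathcal F_k)=\dim\mathrm{Wh}(\mathcal F_K)$.

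The map $\mathcal B_N\to\mathcal B$ is far from smooth, so this is not a formal consequence of local acyclicity. We first build a test function from the Kostant section.

**Lemma 4.2.** There are an affine $R$-scheme $M$ with a $\mathbb G_m$-action, a smooth map $M\to\mathcal B$ factoring through $[M/\mathbb G_m]$, a fixed section $o$, and a function $t$ of weight $1$, such that:

(i) $C(t)=o$.

(ii) The attractor $(q^+)^{-1}(o)$ is $\mathbf A^r\times A$ for an affine space $A$. On it, $t=\mathrm{sum}$, and the map to $\mathcal B$ factors through a section $\mathbf A^r\to\mathcal B_N$ of $w$.

*Proof.* The module $\mathsf H=\bigoplus\mathfrak g_n\otimes H^1(\mathcal Y_R,\omega^n)$ is free and commutes with base change. Give its $n$-th summand weight $n$. Its positive part is $\mathbf A^r$, of weight $1$.

*The chart.* Consider classes $[e/z]\in\mathsf H$, where $z$ is a local coordinate along a section $x$ of $\mathcal Y^\circ_R$, and $e$ is a root vector or the differential of a cocharacter of $T$. By Serre duality on the reduced curve $\mathcal Y_k$, these classes span $\mathsf H_k$, even when $x$ avoids a given finite set. So $\mathsf H$ has a basis $[e_i/z_i]$ with pairwise disjoint sections $x_i$. Define one-parameter families as follows.

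- If $e_i=d\mu$, let $\mathcal V_i$ be a small affine neighbourhood of $x_i$, disjoint from the other sections. For $v_i\in\mathcal V_i$, twist $P_\rho$ by $\mu(\mathcal O(v_i-x_i))$.
- If $e_i$ is a root vector, let $\mathcal V_i=\mathbf A^1$. Reglue at $x_i$ by the element $v_i/z_i$ of the corresponding root subgroup.

This gives a map $\mathcal V=\prod\mathcal V_i\to\mathcal B$ sending a base point $0$ to $P_\rho$. It factors through the quotient by $T$, hence through the quotient by $\mathbb G_m$ acting via $\rho$. It is smooth along $0$. The coordinates $v_i$, or $\pm z_i(v_i)$, define an equivariant map $c:\mathcal V\to\mathsf H$ with $c(0)=0$, whose differential at $0$ is the Kodaira–Spencer isomorphism.

*The function.* The element $f$ defines a nilpotent Higgs field on $P_\rho$. Put
$$A=\bigoplus_{n\ge0}\mathfrak s_n\otimes H^0(\omega^{n+1}),$$
with weight $n+1$ on the $n$-th summand. Using the Serre pairing, set
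$$M=\mathcal V\times A,\qquad o=(0,0),\qquad t(v,a)=\langle f+a,c(v)\rangle.$$
Then $t$ has weight $1$. Property (ii) holds because $\mathfrak s$ is orthogonal to $\mathfrak n$.

*The critical locus.* Since $dt_o=f$, we have $o\subset C(t)$. Let $(\dot v,\dot a)$ be a tangent vector to $C(t)_k$ at $o$. It comes with a nilpotent Higgs field $\phi$ on $P_{\dot v}$ deforming $f$.

The existence of $\phi$ gives $[\dot v,f]=0$ in $H^1(\mathrm{ad}P_\rho\otimes\omega)$. So $\dot v$ is orthogonal to $[f,H^0(\mathrm{ad}P_\rho)]$. The equation $\partial_at=0$ says that $\dot v$ is orthogonal to $A$. By §2.1 these two spaces span $H^0(\mathrm{ad}P_\rho\otimes\omega)$, so $\dot v=0$. Then $\phi=f+\epsilon\dot a$, and $\chi(\phi)=0$ forces $\dot a=0$.

Thus $C(t)$ is unramified over $R$ along $o$, so $o$ is open in $C(t)$. Invert an invariant function that is a unit along $o$, chosen to remove the rest of $C(t)$ and the non-smooth locus of $M\to\mathcal B$. This does not change the attractor of $o$. ∎

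*Proof of Theorem 4.1.* Put $\mathcal G=\mathcal F|_M$ and $Z=\{t=0\}$. Let $\iota_M:M\smallsetminus Z\to M$ be the inclusion. Since $t$ has positive weight, $M^-\subset Z$.

*First, $\mathcal G|_Z$ is ULA.* We have $\Phi(\iota_{M!}\iota_M^*\mathcal G)=\Phi(\mathcal G|_Z)[-1]$. By Proposition 3.2 this is supported at the fixed point $o_k$, so $\mathrm{hyp}^-$ leaves it unchanged. But $\mathrm{hyp}^-$ commutes with $\Phi$, and $\mathrm{hyp}^-(\iota_{M!}\iota_M^*\mathcal G)=0$ because $M^-\subset Z$. Hence $\Phi(\mathcal G|_Z)=0$.

The complex $\mathcal G\otimes t^*\iota_*\overline{\mathbb Q}_\ell$ is an extension of $\mathcal G|_Z[-1]$ by $\mathcal G$, so it is ULA. Therefore
$$\mathcal N=\mathrm{hyp}^+(\mathcal G\otimes t^*\iota_*\overline{\mathbb Q}_\ell)$$
is ULA on $M^0$.

*Second, $\mathcal N_K$ is supported at $o_K$.* The sheaf $\mathcal F_K$ has nilpotent singular support. By (i), $t$ is locally acyclic for $\mathcal G_K$ outside $o_K$. So on $M_K$ the map
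$$\mathcal G\otimes t^*\iota_*\overline{\mathbb Q}_\ell\to\iota_{M*}\iota_M^*\mathcal G$$
has cone supported at $o_K$. The functor $\mathrm{hyp}^+$ kills its target, by the second expression in (1) and the inclusion $M^-\subset Z$.

It follows that $\mathcal N=j_*\mathcal N_K$ is a constant complex on the section $o$. By (ii) and (2), its stalks at $o_k$ and $o_K$ have dimensions $2\dim\mathrm{Wh}(\mathcal F_k)$ and $2\dim\mathrm{Wh}(\mathcal F_K)$. ∎

## 5. Lifting a ramified parameter to an unramified one

Let $\sigma$ be a parameter. Its image $\mathsf G$ is a compact subgroup of $\check G(E)$ for some finite extension $E/\mathbb Q_\ell$, so it is profinite. We view $\sigma$ as a $\mathsf G$-torsor, meaning a compatible system of torsors under the finite quotients of $\mathsf G$.

**Theorem 5.1.** Let $p$ be odd. There are an admissible curve $(\mathcal Y,\mathcal Y^\circ)$, a $\mathsf G$-torsor $\tau$ on $\mathcal Y^\circ\otimes O_\infty$, and an open immersion of a dense open $U\subset X$ into $Y_0\cap\mathcal Y^\circ$, such that:

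1. $\tau|_U\cong\sigma$ over $\mathbb F_q$;
2. the monodromy group of $\tau$ on $\mathcal Y_K$ is all of $\mathsf G$.

### 5.1 Neighbourhoods

Choose a smooth projective lift $\mathcal X/O$ of $X$. Let $\Lambda$ be its local ring at the generic point of $X$. This is a discrete valuation ring with uniformizer $p$ and residue field $F$.

A *neighbourhood* is a connected finite étale $\Lambda$-algebra $\Lambda'$ with a marked maximal ideal of residue field $F$. Its *model* is the normalization $\mathcal Y'$ of $\mathcal X$ in $\Lambda'$.

The special fibre of a model is generically reduced, hence reduced by normality. The generic fibre is smooth. It is geometrically connected, because its field of constants is unramified over $O[1/p]$ with residue field contained in $F$.

**Lemma 5.2.** Let $\Lambda'$ be a neighbourhood. Fix an integer $n_0$, a nonempty finite set $\mathsf B$ of closed points of the generic fibre, and a finite separable extension $F_{\mathfrak m}$ of the residue field at each maximal ideal $\mathfrak m$, with $F_{\mathfrak m}=F$ at the marked one.

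There is a larger neighbourhood, of degree divisible by $n_0$ over $\Lambda'$, which is totally ramified over $\mathsf B$ and whose residue fields above $\mathfrak m$ are all isomorphic to $F_{\mathfrak m}$.

*Proof.* Take a sufficiently divisible $n$. The residue fields are infinite, so at each $\mathfrak m$ some separable monic polynomial of degree $n$ defines a product of copies of $F_{\mathfrak m}$. By weak approximation, some monic polynomial over $\Lambda'$ has these reductions and is Eisenstein at each point of $\mathsf B$. Adjoin a root. ∎

### 5.2 Local lifting

For a closed point $s\in X$, let $\mathcal Y'_s$ be $\mathcal Y'\times_{\mathcal X}\mathrm{Spec}\,\widehat{\mathcal O}_{\mathcal X,s}$ with its closed points removed. Its special fibre is $\mathrm{Spec}\big((\Lambda'/p)\otimes_FF_s\big)$.

Call $\Lambda'$ *adapted at $s$* if the pullback of $\sigma$ to this special fibre extends to a $\mathsf G$-torsor on $\mathcal Y'_s\otimes O_\infty$. This property passes to larger neighbourhoods. It holds automatically when $\sigma$ is unramified at $s$.

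**Proposition 5.3.** Every neighbourhood is contained in one that is adapted at $s$.

*Proof.* Let $\kappa$ be the residue field of $s$, and let $O_s/O$ be the corresponding unramified extension. Choose $z\in\mathcal O_{\mathcal X,s}$ with $\widehat{\mathcal O}_{\mathcal X,s}=O_s[[z]]$.

Put $\Pi=\mathbb Z_\ell(1)\rtimes\mathrm{Gal}(k/\kappa)$. A unit $u$ on an $O_s$-scheme defines a $\Pi$-torsor $\mathrm{Kum}(u)$, by adjoining all unramified constants and all $\ell$-power roots of $u$.

Let $\Omega$ be the closure of $|\kappa|^{\mathbb Z}$ in $\mathbb Z_\ell^\times$. It is an open subgroup. For an integer $c\in\Omega$, the automorphism $(a,g)\mapsto(ca,g)$ of $\Pi$ is inner. Hence
$$\mathrm{Kum}(u^c)\cong\mathrm{Kum}(u).\tag{3}$$

By Grothendieck's monodromy theorem, $\sigma|_{\mathrm{Gal}_{F_s}}$ factors through a quotient $\widetilde\Pi$ that is an extension of $\Pi$ by a finite group. Choosing an open normal subgroup that meets this finite group trivially, we can write
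$$\widetilde\Pi=\Gamma\times_{\overline\Pi}\Pi,$$
with $\Gamma\to\overline\Pi$ a surjection of finite groups.

The Katz–Gabber theorem [Ka, Theorem 1.4.1] functorially extends finite étale covers of $\mathrm{Spec}\,\kappa((z))$ to $\mathbb G_{m,\kappa}$, extending constant and Kummer covers in the obvious way. So our $\widetilde\Pi$-torsor over $F_s$ extends to a torsor on $\mathbb G_{m,\kappa}$ lifting $\mathrm{Kum}(z)$. Let $\theta$ be its pullback to $F\otimes\kappa$.

*Step 1. Lifting the Kummer part.* Choose $n\ge1$ prime to $p$ with $-n\in\Omega$. Choose a power $e$ of $\ell$ that kills the image of $\mathbb Z_\ell(1)$ in $\overline\Pi$. The polynomial
$$y^{n+1}-zy+p^e$$
reduces to $y(y^n-z)$, which is separable over $F$ and has the root $0$. So we may enlarge $\Lambda'$ to contain a root $y$. Put $u=1/y$.

On $\mathcal Y'_s$ the function $y$ is regular, and $y(z-y^n)=p^e$. Hence $u$ is a unit on the generic fibre of $\mathcal Y'_s$. At each maximal ideal of $\Lambda'$, one of the following holds:

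- $y^n\equiv z$, so $u$ is a unit and $u^{-n}\equiv z$;
- $y\equiv0$, so $p^eu$ is a unit and $p^eu\equiv z$.

Over $O_\infty[1/p]$ we have $\mathrm{Kum}(p^eu)\cong\mathrm{Kum}(u)$. So $\mathrm{Kum}(u)$ extends over $\Lambda'\otimes O_s\otimes O_\infty$. By (3), its reduction is isomorphic to $\mathrm{Kum}(z)$; fix such an isomorphism. By the choice of $e$, the induced $\overline\Pi$-torsor $\mathcal T$ already extends over $\Lambda'\otimes O_s$.

*Step 2. Lifting the finite part at the marked ideal.* Every finite separable extension of $F$ lifts to a finite étale $\Lambda$-algebra. So the marked ideal embeds $\mathrm{Gal}_F$ as a closed subgroup of $\pi_1(\Lambda')$. Larger neighbourhoods $\Lambda''$ correspond to the open subgroups containing it. The groups $\pi_1(\Lambda''\otimes O_s)$ therefore have intersection $\mathrm{Gal}_{F\otimes\kappa}$.

The homomorphism $\mathrm{Gal}_{F\otimes\kappa}\to\Gamma$ given by $\theta$ extends to one of these groups. On a smaller one, the extension lifts the homomorphism to $\overline\Pi$ given by $\mathcal T$. After enlarging $\Lambda'$, we thus have a $\Gamma$-torsor $\widetilde{\mathcal T}$ on $\Lambda'\otimes O_s$ lifting $\mathcal T$. At the marked ideal it agrees, as a lift, with the one given by $\theta$.

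*Step 3. The other ideals and the generic fibre.* At each other maximal ideal, these two lifts become isomorphic over a finite separable extension $F_{\mathfrak m}$ of the residue field. On the generic fibre of the model, $\widetilde{\mathcal T}$ is unramified outside a finite set $\mathsf B$.

Apply Lemma 5.2 with $n_0=|\Gamma|$. The two lifts now agree at every maximal ideal. By Abhyankar's lemma in characteristic zero, $\widetilde{\mathcal T}$ is now unramified on the whole generic fibre.

The $\widetilde\Pi$-torsor $\widetilde{\mathcal T}\times_{\mathcal T}\mathrm{Kum}(u)$ is therefore unramified at every point of $\mathcal Y'_s\otimes O_\infty$. Its reduction is the pullback of $\theta$. Push it out along $\widetilde\Pi\to\mathsf G$. ∎

### 5.3 Proof of Theorem 5.1

Apply Proposition 5.3 at each ramified place. We get a neighbourhood adapted at every $s$. Let $\mathcal Y_1$ be its model, with reflexive dualizing sheaf $\omega_1$.

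Choose a dense affine open $U_1\subset X$ over which $\sigma$ is unramified and $\mathcal Y_1\to\mathcal X$ is étale. The marked ideal gives a copy of $U_1$ in the special fibre of $\mathcal Y_1$. By the Weil bounds, this copy contains closed points $s_1,s_2$ with $\deg s_1=\deg s_2+1$.

*Making the curve Gorenstein.* Let $\mathcal M$ be a sufficiently ample line bundle on $\mathcal Y_1$, and put $\mathcal L=\mathcal Hom(\omega_1,\mathcal M)$. It is invertible on the smooth locus $\mathcal Y_1^{sm}$, whose complement is finite.

Choose a section $a$ of $\mathcal L$ that vanishes at $s_1$ and $s_2$ but on no component of the special fibre. Integral sections of $\mathcal L^2$ are Zariski dense among sections on the generic fibre. So by Bertini there is $b\in H^0(\mathcal Y_1^{sm},\mathcal L^2)$ such that $a^2+pb$ has a nonempty reduced zero divisor on the generic fibre.

Let $\mathcal Y$ be the normalization of $\mathcal Y_1$ in the double cover
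$$y^2=a^2+pb.$$
It is the model of a larger neighbourhood. Over $\mathcal Y_1^{sm}$ this hypersurface is already normal, and by adjunction its dualizing sheaf is the pullback of $\omega_1\otimes\mathcal L=\mathcal M$. By reflexivity, $\omega_{\mathcal Y/O}$ is the pullback of $\mathcal M$ everywhere. So it is an ample line bundle.

*Enlarging the geometric monodromy.* Let $\Sigma\subset Y_0$ be the finite set of points above $X\smallsetminus U_1$. Over the marked copy of $U_1$, the curve $Y_0$ consists of two copies $U^\pm=\{y=\pm a\}$ of $U_1$. They meet at the zeros of $a$, in particular above $s_1$ and $s_2$.

Pull $\sigma$ back to $Y_0\smallsetminus\Sigma$. Above each $s_i$, change the gluing between $U^+$ and $U^-$ by the Frobenius automorphism of the torsor $\sigma|_{s_i}$. Call the result $\sigma_0$. It is a $\mathsf G$-torsor defined over $\mathbb F_q$.

The monodromy group of $\sigma_0$ on $(U^+\cup U^-)_k$ contains the geometric monodromy group $\mathsf G^{geo}$ of $\sigma$. The quotient $\mathsf G/\mathsf G^{geo}$ is topologically generated by the Frobenius $\gamma$ of $\mathbb F_q$. A loop crossing from $U^+$ to $U^-$ above $s_1$, and back above $s_2$, maps to
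$$\gamma^{\pm(\deg s_1-\deg s_2)}=\gamma^{\pm1}.$$
So this monodromy group is all of $\mathsf G$.

*Patching.* We patch $\sigma_0$ with the torsors on $\mathcal Y_s\otimes O_\infty$, for $s\notin U_1$, by Harbater's method [HaSt]. Fix a finite quotient of $\mathsf G$. The corresponding local torsors are defined over a finite extension $O'\subset O_\infty$ of $O$. By normalization they extend to finite algebras over the completed local rings at $\Sigma$.

Modulo each power of $p$, the torsor $\sigma_0$ lifts uniquely away from $\Sigma$, and so do its identifications with the local torsors. Formal gluing gives compatible coherent algebras on the thickenings of $Y_0$. Grothendieck's existence theorem gives a finite cover of $\mathcal Y_{O'}$ with a group action.

This cover is a torsor outside $\Sigma$. Indeed, every point specializes to a closed point of $Y_0$, and there the assertion can be checked on the completed local ring. The construction is functorial, so the finite quotients assemble into a $\mathsf G$-torsor $\tau$ on $(\mathcal Y\smallsetminus\Sigma)\otimes O_\infty$ extending $\sigma_0$.

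The monodromy group of $\tau$ on $(\mathcal Y\smallsetminus\Sigma)_R$ is $\mathsf G$, since this already holds on $(U^+\cup U^-)_k$. That scheme is normal and irreducible, so the monodromy group on $\mathcal Y_K$ is also $\mathsf G$.

Finally, let $\mathcal Y^\circ$ be the smooth locus of $\mathcal Y\smallsetminus\Sigma$, and put $U=U^+\cap\mathcal Y^\circ$. ∎

## 6. Proofs of the main results

If $p=2$, then $G$ is a torus and the results follow from class field theory and its geometric form. So let $p$ be odd. Different normalizations of the Satake isomorphism change $\sigma$ by the Chevalley involution or a central quadratic twist. This does not affect the statements.

### 6.1 The automorphic function

Assume that $\sigma$ is irreducible and that the centre of $G$ is a torus. Take $(\mathcal Y,\mathcal Y^\circ,\tau,U)$ from Theorem 5.1. The local system $\tau_K$ has the same image as $\sigma$, so it is irreducible. Let $\mathcal F_K$ be its eigensheaf from Theorem 2.2.

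Choose an automorphism $\mathrm{Fr}$ of $K$ that fixes $O_\infty$ and lifts the Frobenius of $k/\mathbb F_q$. The Satake kernels have their standard $\mathrm{Fr}$-structures, normalized using $q^{1/2}$. The local system $\tau$ has one because it is defined over $O_\infty$.

So $\mathrm{Fr}^*$ is an autoequivalence of the category of $\tau_K$-eigensheaves, and it preserves perversity. By Theorem 2.2, $\mathrm{Fr}^*\mathcal F_K\cong\mathcal F_K$ as eigensheaves. By Lemma 2.1, $\mathcal F_k$ is then a Weil eigensheaf on $\mathrm{Bun}_G(Y_0)$. Its eigenvalue on $U$ is $\sigma$, with its given arithmetic structure.

By Theorem 4.1, $\dim\mathrm{Wh}(\mathcal F_k)=1$. By (2), $R\Gamma_c(\mathbf A^r_k,\mathcal E\otimes\mathrm{sum}^*\mathcal L_\psi)$ is one-dimensional. The Grothendieck–Lefschetz formula gives
$$\sum_{x\in\mathbb F_q^r}\mathrm{Tr}(\mathrm{Frob},\mathcal E_x)\,\psi(x_1+\dots+x_r)\ne0.\tag{4}$$

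The ring of rational functions on $Y_0$ is $F\times F'$, where $F'$ is a product of function fields. Its adèle ring is $\mathbb A\times\mathbb A'$, and $\prod_y\widehat{\mathcal O}_{Y_0,y}$ is a compact open subring. Each $(g,g')\in G(\mathbb A)\times G(\mathbb A')$ defines a bundle $P_{(g,g')}$ on $Y_0$.

A rational generator $(\eta,\eta')$ of $\omega$ gives a presentation $P_\rho=P_{(g_0,g_0')}$, with $g_0$ and $g_0'$ in $T$. Define
$$h(g)=\mathrm{Tr}\big(\mathrm{Frob},(\mathcal F_k)_{P_{(g,g'_0)}}\big).$$
This is a function on $G(F)\backslash G(\mathbb A)$, right invariant under a compact open subgroup. By the usual sheaf–function dictionary [FGV, §1], it is a Hecke eigenfunction at each $v\in U$, with Satake parameter $\sigma(\mathrm{Frob}_v)^{ss}$.

For $n\in N(\mathbb A)$, the bundle $P_{(ng_0,g_0')}$ comes from a point of $\mathcal B_N$. Its image under $w$ is $(\mathrm{Res}(n_i\eta))_i$, where the $n_i$ are the simple root coordinates of $n$. This is a surjective homomorphism $N(\mathbb A)\to\mathbb F_q^r$, trivial on $N(F)$. The character $\psi_N(n)=\psi(\sum_i\mathrm{Res}(n_i\eta))$ is generic, and (4) says that
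$$\int_{N(F)\backslash N(\mathbb A)}h(ng_0)\,\psi_N(n)\,dn\ne0.\tag{5}$$

*Proof of Theorem C.* Choose $D$ so large that $X\smallsetminus D\subset U$ and that $\mathcal O_X(-D)$, extended by zero to the other components, is an ideal of $\mathcal O_{Y_0}$. Let $Y'$ be the subscheme it defines. Then $Y_0$ is the pinching $X\sqcup_DY'$.

A bundle on $X$ trivialized over $D$ can be glued to $P_{(1,g_0')}|_{Y'}$ [Fe]. This defines a map $\mathrm{Bun}_{G,D}(X)\to\mathrm{Bun}_G(Y_0)$ that commutes with Hecke correspondences over $X\smallsetminus D$. The pullback of $\mathcal F_k$ is a Weil eigensheaf with trace function $h\ne0$. ∎

### 6.2 General centre

For general $G$ with centre $Z_G$, put $G'=(G\times T)/Z_G$. Its centre is a torus and its Weyl group is $W$. The map $\check G'\to\check G$ is surjective, with kernel a central torus $S$.

Choose a subgroup of $\check G'$ mapping isogenously onto $\check G$. The obstruction to lifting $\sigma$ to it dies in $H^2(\mathrm{Gal}_F,S[n])$ for some $n$, by Tate's theorem $H^2(\mathrm{Gal}_F,\mathbb Q/\mathbb Z)=0$ [Se, §6]. So $\sigma$ lifts to a finite cover of $\check G$ inside $\check G'$. The lift is again an irreducible parameter.

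Apply §6.1 to $G'$, and restrict $g\mapsto h(gg_0)$ to $G(\mathbb A)$. The inclusions of spherical Hecke algebras correspond under Satake to $\check G'\to\check G$. So for every $G$ and every irreducible $\sigma$, we have a function $h$ on $G(F)\backslash G(\mathbb A)$ of finite level, with a nonzero Whittaker coefficient and with Hecke eigenvalues $\sigma$ at almost all places.

### 6.3 Proof of Theorem A

Let $\sigma$ be irreducible. A function of finite level that is a spherical Hecke eigenfunction at some place is an automorphic form [BJ, §5]. We show that $h$ is cuspidal.

If it is not, take a parabolic subgroup minimal among those along which $h$ has nonzero constant term, and let $L\neq G$ be its Levi subgroup. The constant term yields a cuspidal representation of $L(\mathbb A)$ whose Satake parameters map to those of $h$ at almost all places.

Twist it by an unramified character so that its central character has finite order, apply [VL], and twist back. We obtain a semisimple representation $\sigma'$ of the Weil group with values in $\check L$. At almost all places, its Frobenius classes in $\check G$ have the same semisimple parts as those of $\sigma$.

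By Chebotarev, $\sigma$ and $\sigma'$ define isomorphic semisimple representations on $\mathrm{Lie}\,\check G$. The invariants of $\sigma'$ contain $\mathrm{Lie}\,Z(\check L)$. The invariants of the irreducible $\sigma$ are $\mathrm{Lie}\,Z(\check G)$, which has smaller dimension. This contradiction shows that $h$ is cuspidal.

The connected centre of $G$ acts on $h$ by a character at almost all places, and hence at all places by weak approximation. So $h$ generates a finite direct sum of cuspidal representations. Each summand has the required Satake parameters. By (5), at least one is globally generic.

For arbitrary $\sigma$, replace it by its semisimplification. This is an irreducible parameter for a Levi subgroup $L$, and $p\nmid|W_L|$. Take the corresponding cuspidal representation of $L(\mathbb A)$. Every irreducible constituent of its normalized parabolic induction is automorphic [La, Proposition 2], and has the required Satake parameters almost everywhere. ∎

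### 6.4 Proof of Corollary B

By [VL, §12], there is a continuous, almost everywhere unramified homomorphism $\sigma_\pi:\mathrm{Gal}_F\to{}^LH(\overline{\mathbb Q}_\ell)$ that matches the Satake parameters of $\pi$ at almost all places. Apply Theorem A over $F_1$ to the restriction of $\xi\circ\sigma_\pi$. ∎
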